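\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Subcritical quasi-periodic operators on $\R^d$]{Absolutely continuous spectrum of subcritical quasi-periodic Schr\"odinger operators on $\R^d$}
\author{Claude}
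\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $-\Delta+V$ on $L^2(\R^d)$, where $V$ is an analytic quasi-periodic potential of arbitrary size with $d+1$ Diophantine frequencies. Call an energy subcritical if the spectrum near it stays real when the phase is given a small imaginary part. We prove that in the subcritical region the spectrum is purely absolutely continuous for every phase. For Diophantine frequencies, this carries the spectral conclusion of Avila's almost reducibility theorem to all dimensions. The subcritical region is the zero set of an acceleration, is open in the energy and the potential, and contains all high energies. In particular, every analytic periodic operator keeps purely absolutely continuous spectrum on the whole line under a small Diophantine modulation.
\end{abstract}

\maketitle

\section{Introduction and main results}

A Schr\"odinger operator on $L^2(\R^d)$ with a bounded periodic potential has purely absolutely continuous (\textit{ac}) spectrum, however large the potential is \cite{Tho73}. A single additional incommensurate frequency destroys Floquet theory, and eigenvalues may appear. One then wants to know at which energies the spectrum remains \textit{ac}. We give a criterion for this in \textit{arbitrary} dimension, with \textit{no smallness} assumption.

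For $d=1$ this question is well understood. Dinaburg--Sinai \cite{DS75} found \textit{ac} spectrum by a KAM argument, and Eliasson \cite{Eli92} showed that the spectrum is purely \textit{ac} at high energy or small coupling. At large coupling there is localization at low energy \cite{FSW90,BKV17}. The division between these regimes is explained by Avila's global theory \cite{Avi15}, which classifies energies according to what happens when the phase becomes complex. His almost reducibility theorem \cite{Avi10,Avi23} implies that the \textit{subcritical} part of the spectrum is purely \textit{ac}. See You--Zhou \cite{YZ14} for operators on $\R$ with two frequencies. All of this rests on $2\times2$ transfer matrices.

For $d\geq2$ there are no such matrices, and the known results are perturbative. Karpeshina--Shterenberg \cite{KS19} in the plane, and Karpeshina--Parnovski--Shterenberg \cite{KPS20} for almost all frequencies in any dimension, proved for trigonometric polynomials that the \textit{ac} spectrum contains a half-line. They do not exclude singular spectrum there. For analytic potentials with coupling $\lambda$ and frequencies of length $K$, Shi \cite{Shi20} proved that a long bounded interval contains no eigenvalues if $\lambda/K^2$ is small and a small set of frequencies is removed. He conjectured that the spectrum there is purely \textit{ac}, raised the problem of treating all energies, and proposed a parameter for the phase transition. For lattice operators we refer to Bourgain \cite{Bou02}, Kr\"uger \cite{Kru13} and Li--Wang--You--Zhou \cite{LWYZ26}.

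We study the class that corresponds to Avila's, namely a crystal with one incommensurate modulation. Let $\omega_1,\dots,\omega_d$ be a basis of $\R^d$ and let $\omega_{d+1}=\sum_j\alpha_j\omega_j$. Throughout the paper $\alpha\in\R^d$ is \textit{Diophantine}: for some $c_0,\tau>0$,
\begin{equation}\label{dc}
\dist(j\cdot\alpha,\Z)\geq c_0|j|^{-\tau}\quad\text{for all } j\in\Z^d\setminus\{0\}.
\end{equation}
Let $\T=\R/2\pi\Z$ and $0<\rho\le1$. Denote by $\mathcal A_\rho$ the space of real functions on $\T^{d+1}$ with
\[
|V|_\rho=\sum_{k\in\Z^{d+1}}|\widehat V_k|e^{\rho|k|}<\infty .
\]
For $V\in\mathcal A_\rho$ we consider on $L^2(\R^d)$ the operators
\begin{equation}\label{op}
H(\theta)=-\Delta+V(\omega_1\cdot x,\dots,\omega_d\cdot x,\ \theta+\omega_{d+1}\cdot x).
\end{equation}
Phases in the first $d$ variables can be removed by translating $x$.

\begin{defn}
An energy $E\in\R$ is \textit{subcritical} for $V$ if there are a complex neighbourhood $U$ of $E$ and $\eta_0\in(0,\rho)$ such that
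\[
\sigma(H(\theta+i\eta))\cap U\subset\R\quad\text{for all }\theta\in\R,\ |\eta|\le\eta_0 .
\]
\end{defn}

Our main result is

\begin{thm}\label{main}
Let $d\geq1$, let $\alpha$ satisfy \eqref{dc} and let $V\in\mathcal A_\rho$. Then for every $\theta\in\R$, the spectrum of $H(\theta)$ in the open set of subcritical energies is purely absolutely continuous.
\end{thm}

The next theorem describes the subcritical region. It uses the \textit{acceleration} $\mathfrak a(E)\geq0$, defined in \eqref{acc} as the slope at $\eta=0^+$ of a regularized logarithm of $\det(H(\theta+i\eta)-E)$ per unit volume.

\begin{thm}\label{region}
Let $d\ge1$ and let $\alpha$ satisfy \eqref{dc}.
\begin{itemize}
\item[(i)] An energy $E$ is subcritical if and only if $\mathfrak a(E)=0$. Otherwise $\mathfrak a(E)\geq10^{-3}$.
\item[(ii)] The set of pairs $(E,V)$ such that $E$ is subcritical for $V$ is open in $\R\times\mathcal A_\rho$.
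\item[(iii)] For every $v>0$ there is $E_*$ such that all $E\geq E_*$ are subcritical for all $V$ with $|V|_\rho\le v$.
\end{itemize}
\end{thm}

\begin{cor}\label{thomas}
Let $W\in\mathcal A_\rho$ be of any size and independent of the last variable, so that it defines a periodic operator. There is $\varepsilon_0>0$ such that if $|V-W|_\rho<\varepsilon_0$, then $H(\theta)$ has purely absolutely continuous spectrum on all of $\R$ for every $\theta\in\R$.
\end{cor}

\begin{rem}
\begin{itemize}
\item[(1)] We know of no earlier criterion for \textit{ac} spectrum of \eqref{op} with $d\geq2$ that involves neither small coupling nor high energy. No frequencies are removed beyond \eqref{dc}.
\item[(2)] For $d=1$, energies that are subcritical in the sense of \cite{Avi15} are subcritical in our sense. The hypothesis of Theorem \ref{main} cannot be dropped, by \cite{FSW90,BKV17}.
\item[(3)] Theorem \ref{main} says that singular spectrum at $E$ forces non-real spectrum arbitrarily near $E$ for arbitrarily small $\eta$. In one dimension, the link between localization and non-real spectrum is studied in \cite{Lon19,WWYZ23}.
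\item[(4)] With $W=0$ and a rescaling, Corollary \ref{thomas} gives purely \textit{ac} spectrum at all energies when $\lambda/K^2$ is small. This answers the questions of \cite{Shi20} on \textit{ac} spectrum for the class \eqref{op}, and $\mathfrak a(E)$ is a transition parameter which makes sense at every coupling.
\item[(5)] The proof uses that there are exactly $d+1$ frequencies, while \cite{KPS20,Shi20} allow any number. So our results do not contain theirs. We do not treat Liouville frequencies, and we prove only the gap in Theorem \ref{region}(i), not that $\mathfrak a$ is an integer.
\end{itemize}
\end{rem}

We now sketch the proof. As in \cite{Shi20} we pass to momentum space. The dual of \eqref{op} is an operator on $\Z$ with infinite-dimensional fibers and infinite range, driven by the shift by $\alpha$ on the $d$-torus. There are four steps.
\begin{itemize}
\item We prove a large deviation theorem (LDT) for Green's functions which starts from a single scale. Subharmonic estimates for determinants go back to \cite{BG00,GS01,BJ02}. The new point is to use the \textit{positive} operator $A^*A$, where $A$ is a regularization of the dual minus $E$. Fischer's inequality then takes the place of the invertibility of transfer matrices.
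\item The initial scale comes from subcriticality. We bound cofactors from above by a Fuglede--Kadison determinant at complex phase, and determinants from below by Szeg\H o's inequality. For $d=1$, a relation between the acceleration and decay for the dual was found in \cite{GJYZ23}.
\item This needs the Fuglede--Kadison determinant to be non-zero, and in the continuum no Thouless formula provides that. We obtain it at large complex momentum, in the spirit of \cite{Tho73}, and return to real momentum by convexity.
\item Absolute continuity is deduced from the LDT without proving localization for the dual. At resolution $e^{-s}$ the spectral measure is semi-algebraic of degree $s^C$. A quantitative Sard argument (compare \cite{Yom83}) then shows that its Poisson integrals converge in $L^1$.
\end{itemize}

Section 2 contains preliminaries. The LDT is proved in \S3 and its initial scale is verified in \S4. Theorem \ref{region} is proved in \S5 and Theorem \ref{main} in \S6. Four auxiliary lemmas are proved in the appendices.

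\section{Preliminaries}

\subsection{Some notation}
Constants $C,c>0$ may depend on $d,\rho$, the frequencies and objects already fixed, but not on large parameters such as $N,M,\kappa,s,\mu$. We write $|\cdot|$ for the maximum norm on lattices and the Euclidean norm on $\C^d$. For $\Z^d$-periodic sets, $\mes$ is the measure in $[0,1]^d$.

Taking $\omega_j\cdot x$, $j\le d$, as coordinates, we have
\[
H(\theta)=Q(-i\nabla)+V(x,\theta+\alpha\cdot x)
\]
with a positive definite quadratic form $Q$. Its bilinear form on $\C^d$ is $Q(\cdot,\cdot)$. We write $k=(m,n)\in\Z^d\times\Z$ and $k_\alpha=m+n\alpha$. By \eqref{dc}, $|k_\alpha|\geq c|k|^{-\tau}$ for $k\ne0$, and the points $j\alpha$, $|j|\le K$, are $CK^{-c}$-dense modulo $\Z^d$.

Let $\delta_k$ be the standard basis of $\ell^2(\Z^{d+1})$. For $Z\subset\Z^{d+1}$, let $\one_Z$ be the coordinate projection and $T_Z$ the compression of an operator $T$. A set $I\subset\Z$ is identified with $\Z^d\times I$. The entries of $T$ are $T(k,k')$, and its \textit{blocks} $T_{nn'}=\one_nT\one_{n'}$ are operators on $\ell^2(\Z^d)$. Put
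\[
\|T\|_\gamma=\sum_{j\in\Z}e^{\gamma|j|}\sup_n\|T_{n+j,n}\| ,
\]
and define $\|T\|_{\gamma,\tr}$ in the same way with the trace norm $\|\cdot\|_{\tr}$. These norms are submultiplicative and dominate the operator norm. Finally, $T_\eta$ is the operator with blocks $e^{\eta(n-n')}T_{nn'}$.

\subsection{Aubry duality}
For $\xi\in\C^d$ define
\[
(h(\xi)u)(k)=Q(\xi+k_\alpha)u(k)+(\widehat Vu)(k),\qquad(\widehat Vu)(k)=\sum_{k'}\widehat V_{k-k'}u(k'),
\]
and $G(z;\xi)=(h(\xi)-z)^{-1}$. A family $T(\xi)$ is \textit{covariant} if
\[
T(\xi+j_\alpha)(k,k')=T(\xi)(k+j,k'+j)\quad\text{for all } j\in\Z^{d+1}.
\]
In that case $T(\xi+\alpha)_{nn'}=T(\xi)_{n+1,n'+1}$, and norms of blocks and determinants of $T_I$ are $\Z^d$-periodic in $\xi$. The family $h$ is covariant.

\begin{lem}\label{dual}
{\rm(i)} Let $|\eta|<\rho$. Then $z\notin\sigma(H(\theta-i\eta))$ for all real $\theta$ if and only if $h_\eta(\xi)-z$ has an inverse that is essentially bounded in $\xi\in\R^d$.

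{\rm(ii)} Let $\widehat\psi$ be the indicator function of a box $\Pi\subset\R^d$, and let $\Pi_k=\Pi\cap(\Pi-k_\alpha)$. For $z\notin\R$ and $\theta\in\R$,
\begin{equation}\label{borel}
\langle\psi,(H(\theta)-z)^{-1}\psi\rangle=\sum_{k}e^{in\theta}\int_{\Pi_k}G(z;\xi)(k,0)\,d\xi .
\end{equation}
\end{lem}

\begin{proof}
(i) Send $u(x,\theta)=\sum e^{in\theta}u_n(x)$ to $(\widehat u_n(\xi+k_\alpha))_k$. This is a unitary equivalence between $\int^\oplus_\T H(\theta-i\eta)\,d\theta$ and $\int^\oplus_{[0,1]^d}h_\eta(\xi)\,d\xi$. It remains to note that the potential is norm continuous in $\theta$.

(ii) By the Combes--Thomas estimate, $G(z;\xi)(k,0)$ decays exponentially in $k$, uniformly in $\xi$. Substitution shows that the Fourier transform of $(H(\theta)-z)^{-1}\psi$ at $p$ is $\sum_ke^{in\theta}G(z;p-k_\alpha)(k,0)\widehat\psi(p-k_\alpha)$.
\end{proof}

Let $|V|_\rho\le v$ and $T=h(\xi)-z$. Call $k$ \textit{resonant} if $|Q(\xi+k_\alpha)-z|\le v+1$. If $Z$ has no resonant points, the Neumann series gives $\|T_Z^{-1}\|\le1$. If moreover $Tu=0$ on $Z$, then $\one_Zu=-T_Z^{-1}\widehat V\one_{Z^c}u$, and the same series gives
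\begin{equation}\label{nonres}
|u(k)|\le v\sum_{k'\notin Z}e^{-\rho|k-k'|}|u(k')|\qquad(k\in Z).
\end{equation}

\subsection{Determinants}
Let $C_0$ be a large constant and let
\[
\mu>C_0(1+|z|+|V|_\rho),\qquad|\Im\xi|\le\sqrt\mu/C_0 .
\]
Let $\chi(\xi)$ be multiplication by $\mu(1+Q(\xi+k_\alpha)/\mu)^{-d}$. With $t=Q(\Re\xi+k_\alpha)/\mu$, we have $Q(\xi+k_\alpha)/\mu=t+O((1+t)/C_0)$, and its real part is at least $t-O(C_0^{-2})$. Hence $\Re(Q+\chi)\geq c\mu$ and $\|\chi\|_{\rho,\tr}\le C\mu^{1+d/2}$. By the Neumann series, $R=(h-z+\chi)^{-1}$ satisfies $\|R\|_\rho\le1$. We put
\[
A=R(h-z)=1-R\chi .
\]
For $\zeta\in\R^d$ with $2|\zeta|+2\le\sqrt\mu/C_0$, put
\begin{equation}\label{defB}
B(\xi)=A(\bar\xi+i\zeta)^*A(\xi+i\zeta).
\end{equation}
Unless stated otherwise, $\zeta=0$. This family is admissible with constant $P=C\mu^{d+2}$, in the following sense.

\begin{defn}
A covariant family $B$ is \textit{admissible} with constant $P\geq2$ if it is holomorphic on the tube $|\Im\xi|\le1$, satisfies $\|B-1\|_{\rho,\tr}\le P$ there, and $B(\xi)\geq0$ for real $\xi$.
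\end{defn}

We recall some facts on Fredholm determinants \cite{Sim05}. If $K$ is trace class, then $\det(1-K)$ and the adjugate $\det(1-K)(1-K)^{-1}$ are entire in $K$ and bounded by $e^{\|K\|_{\tr}}$. At most $2\|K\|_{\tr}$ eigenvalues of $K$ have modulus $\geq1/2$, so
\begin{equation}\label{lower}
\log|\det(1-K)|\geq-2\|K\|_{\tr}\big(1+\log^+\|(1-K)^{-1}\|\big).
\end{equation}
For admissible $B$ and finite $I\subset\Z$ we have $\|B_I-1\|_{\tr}\le P|I|$. For real $\xi$ and finite $I\subset J$, Fischer's inequality gives
\begin{equation}\label{fischer}
\det B_J\le\det B_I\,\det B_{J\setminus I}\le e^{P|J\setminus I|}\det B_I .
\end{equation}

The essentially bounded covariant families on $\R^d$ form a von Neumann algebra $\mathcal M$, with the faithful normal semifinite trace
\[
\Tr T=\int_{[0,1]^d}\tr T(\xi)_{00}\,d\xi .
\]
If $T\in\mathcal M$ and $\Tr|T-1|<\infty$, let $\ell(T)=\Tr\log|T|\in[-\infty,\infty)$. This is the logarithm of the Fuglede--Kadison determinant. We use the following results of Brown \cite{Bro86}:
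\begin{itemize}
\item $\ell(ST)=\ell(S)+\ell(T)$ and $\ell(T^*)=\ell(T)$.
\item If $T(w)-1$ is holomorphic in the norm $\Tr|\cdot|$, then $\ell(T(w))$ is subharmonic in $w$ or identically $-\infty$.
\end{itemize}

\begin{lem}\label{convex}
Let $T\in\mathcal M$ and $\sup_\xi\|T-1\|_{\rho,\tr}<\infty$. Then $\eta\mapsto\ell(T_\eta)$ is convex on $(-\rho,\rho)$ or identically $-\infty$. It is finite and affine on every open interval on which $T_\eta$ is invertible in $\mathcal M$.
\end{lem}

\begin{proof}
The function is subharmonic in complex $\eta$. It does not depend on $\Im\eta$, since an imaginary shift is a trace preserving automorphism. Where $T_\eta$ is invertible, $-\ell(T_\eta)=\ell(T_\eta^{-1})$ is subharmonic as well.
\end{proof}

Let $z=E$ be real. We show in Lemma \ref{finite} that $\ell(A)>-\infty$, so we may define
\begin{equation}\label{acc}
\mathfrak a(E)=\lim_{\eta\downarrow0}\frac{\ell(A_\eta)+\ell(A_{-\eta})-2\ell(A)}{2\eta}\geq0 .
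\end{equation}
Changing $\mu$ to $\mu'$ multiplies $A$ on the left by $1+R'(\chi-\chi')$, whose inverse is $1+R(\chi'-\chi)$. By Lemma \ref{convex}, this affects neither $\mathfrak a(E)$ nor the finiteness of $\ell(A)$.

\subsection{Semi-algebraic sets}
A set has \textit{degree at most $D$} if it is a Boolean combination of sign conditions on at most $D$ polynomials of degree at most $D$. The degree of a function is that of its graph. We use three standard facts, in a fixed number of variables.
\begin{itemize}
\item[(S1)] A set defined by a first order formula in sets of degree $\le D$ has degree $\le D^C$, and hence at most $D^C$ components \cite{BPR06}.
\item[(S2)] A semi-algebraic function of one variable is $C^1$ and monotone on each interval of the complement of a finite set \cite{BPR06}. By (S1), $D^C$ points suffice.
\item[(S3)] A subset of a unit cube with degree $\le D$ and measure $\geq\beta$ contains a cube of side $\beta D^{-C}$. Indeed, its boundary lies in an algebraic hypersurface of degree $\le D^2$, whose $\epsilon$-neighbourhood in the cube has measure $\le D^C\epsilon$ \cite{Won93}.
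\end{itemize}
Here $D\geq2$.

\section{LDT for Green's functions}

In this section $B$ is any admissible family with constant $P$, and $0<\gamma\le\rho$.

\begin{defn}
A point $\xi\in\R^d$ is \textit{$(N,\gamma,L)$-good} if there are rows of blocks $g=(g_n)$ and $r=(r_n)$ with
\[
gB(\xi)=\one_0+r,\qquad\|g_n\|\le e^{L-\gamma|n|},\qquad\|r_n\|\le e^{L-\gamma\max(|n|,N)} .
\]
\end{defn}

The following two properties are immediate.
\begin{itemize}
\item[(G1)] Let $I=[-N,N]$. If $\|(B_I^{-1})_{0n}\|\le e^{L-\gamma|n|}$ for $n\in I$, then $\xi$ is $(N,\gamma,L+\log2P)$-good. One takes $g=\one_0B_I^{-1}\one_I$.
\item[(G2)] If $\xi$ is $(N,\gamma,L)$-good for $B$ and $\|B'(\xi)-B(\xi)\|_\gamma\le e^{-\gamma N}$, then $\xi$ is $(N,\gamma,L+1)$-good for $B'$.
\end{itemize}

\begin{thm}[LDT]\label{ldt}
There are $\sigma\in(0,1/10)$, $q>1$ and $N_*$, depending only on $d$ and $\alpha$, with the following property. Suppose that
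\begin{equation}\label{par}
N\geq\max(N_*,P),\qquad\log N\le L\le\gamma N/100,
\end{equation}
and that all $\xi$ outside a set of measure $N^{-q}$ are $(N,\gamma,L)$-good. Then for every integer $M\geq N^q$, all $\xi$ outside a set of measure $e^{-M^\sigma}$ are $(M,\gamma/2,4M^{1-\sigma})$-good.
\end{thm}

We say that $B$ satisfies the \textit{initial estimate} if these hypotheses hold for some $N,\gamma,L$ with $L\le\gamma N/100-1$. The extra room is for (G2).

\begin{proof}[\bf Proof of Theorem \ref{ldt}]
Put $f_N(\xi)=\det B_{[-N,N]}(\xi)$ and $f_N^*=\max_{\R^d}f_N$.

\medskip
{\bf STEP 1: Large deviations for determinants}

\begin{lem}\label{det}
There is $\sigma\in(0,1/10)$ such that the following holds for large $M$. If $P\le M^\sigma$ and $f_{2M}^*\geq e^{-M^{1+\sigma}}$, then for some $N'\in[M,2M]$ we have $f_{N'}^*\geq e^{-3M^{1+\sigma}}$ and
\[
\mes\big\{\xi:\ f_{N'}(\xi)<f_{N'}^*\,e^{-(N')^{1-\sigma}}\big\}\le e^{-(N')^\sigma}.
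\]
\end{lem}

\begin{proof}
Let $S=5M^{1+\sigma}$ and $K=\lfloor\sqrt M\rfloor$. For every $N'\in[M,2M]$ we have $|f_{N'}|\le e^S$ on the tube, and $f^*_{N'}\geq e^{-3M^{1+\sigma}}$ by \eqref{fischer}. By the pigeonhole principle, some $N'\in\{M+jK:0\le j<K\}$ satisfies $f^*_{N'+K}\geq e^{-2S/K}f^*_{N'}$.

Let $\xi_*$ maximize $f_{N'+K}$. For $|j|\le K$, covariance and \eqref{fischer} give
\[
f_{N'}(\xi_*+j\alpha)=\det B_{[-N',N']+j}(\xi_*)\geq e^{-2PK}f^*_{N'+K}\geq e^{-CM^{1/2+\sigma}}f^*_{N'} .
\]
We fix $\sigma$ so small that the points $\xi_*+j\alpha$ are $M^{-5\sigma}$-dense modulo $\Z^d$. By Lemma \ref{bern}(i), $|f_{N'}|\le f_{N'}^*e^{CM^{1-4\sigma}}$ on the complex balls of radius $6M^{-5\sigma}$ around them. Apply Lemma \ref{cartan} in each ball with $t=M^{2\sigma}$. We get $f_{N'}\geq f_{N'}^*e^{-CM^{1-2\sigma}}$ outside a set of measure $CKe^{-M^{2\sigma}}$.
\end{proof}

{\bf STEP 2: From one scale to the next}

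\smallskip
Let $a=\lceil3/\sigma\rceil$ and $q=4a^2(d+1)$. Assume the hypotheses of the theorem, and let $M\in[N^a,N^{2a^2}]$ and $\gamma'=\gamma-10L/N$. We claim:
\begin{equation}\label{step}
\begin{gathered}
\text{for some $N'\in[M,2M]$, all $\xi$ outside a set of measure $e^{-(N')^\sigma}$}\\
\text{are $(N',\gamma',2(N')^{1-\sigma})$-good.}
\end{gathered}
\end{equation}

Let $J=[-2M,2M]$. Outside a set of measure $5M^{-2d-1}$, all the points $\xi+n\alpha$, $n\in J$, are $(N,\gamma,L)$-good. Call the remaining set $\Omega$ and fix $\xi\in\Omega$. For $n\in J$, use the shifted rows $g,r$ of $\xi+n\alpha$ as the $n$-th rows of two matrices $\mathcal G,\mathcal R$, and let the other rows be zero. Then
\[
\mathcal GB=\one_J+\mathcal R,\qquad\|\mathcal G\|_{\gamma'}\le e^{2L},\qquad\|\mathcal R\|_{\gamma'}\le3Ne^{-9L}\le\tfrac12 .
\]
So $\mathcal H=(1+\mathcal R)^{-1}\mathcal G$ satisfies $\|\mathcal H\|_{\gamma'}\le2e^{2L}$, and $u=\mathcal HBu$ for all $u$ supported in $J$. Since $B\geq0$,
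\[
\|u\|^2\le4e^{4L}\|Bu\|^2\le8Pe^{4L}\langle u,Bu\rangle .
\]
Hence $\|B_I^{-1}\|\le e^{6L}$ for every $I\subset J$. By \eqref{lower}, $\log f_{2M}(\xi)\geq-70PLM\geq-M^{1+\sigma}$. Thus Lemma \ref{det} applies and gives $N'$. Let $I=[-N',N']$.

For $n\in I$ and $u=B_I^{-1}\one_n\phi$ we have $Bu=\one_n\phi+\one_{I^c}Bu$. Inserting this in $u=\mathcal HBu$ gives
\[
\|(B_I^{-1})_{0n}\|\le2e^{2L-\gamma'|n|}+4Pe^{8L-\gamma'N'}\le e^{10L-\gamma'|n|}\qquad(\xi\in\Omega).
\]
The cofactor $F_n=f_{N'}(B_I^{-1})_{0n}$ is holomorphic and bounded by $e^S$ on the tube, where $S=5M^{1+\sigma}$. On $\Omega$ it is bounded by $f_{N'}^*e^{10L-\gamma'|n|}$, and this number is at least $e^{-S}$. By Lemma \ref{bern}(ii),
\[
\|F_n(\xi)\|\le2f_{N'}^*e^{10L-\gamma'|n|}\qquad\text{for \textit{all} }\xi\in\R^d .
\]
Dividing by $f_{N'}$ and using Lemma \ref{det} and (G1), we obtain \eqref{step}.

\medskip
{\bf STEP 3: Iteration}

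\smallskip
Start from $(N_0,\gamma_0,L_0)=(N,\gamma,L)$ and apply \eqref{step} repeatedly with $M=N_j^a$. This gives
\[
N_{j+1}\in[N_j^a,2N_j^a],\qquad L_{j+1}=2N_{j+1}^{1-\sigma},\qquad\gamma_{j+1}=\gamma_j-10L_j/N_j .
\]
Here $L_{j+1}/N_{j+1}\le2N_j^{-3}$, while $\gamma\geq100/N$ by \eqref{par}. Hence $\gamma_j\geq\gamma/2$ for all $j$, and the hypotheses persist. Every $M\geq N^q$ lies in some $[N_j^a,N_j^{2a^2}]$, and \eqref{step} for this $M$ proves the theorem.
\end{proof}

\section{The initial scale}

\subsection{Large real and complex momenta}

\begin{prop}\label{large}
Let $|V|_\rho\le v$ and $z=E\in\R$.
\begin{itemize}
\item[(a)] If $E\geq E_*(v)$, then for a suitable $\mu$ the family \eqref{defB} with $\zeta=0$ satisfies the initial estimate.
\item[(b)] For every $E$ there are $\zeta$ and $\mu$ such that the family \eqref{defB} satisfies the initial estimate.
\end{itemize}
\end{prop}

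\begin{proof}
Let $\kappa$ be large. In case (a) put $E=\kappa^2$. In case (b), use the Borel--Cantelli lemma to choose a unit vector $\mathbf n$ with $|\mathbf n\cdot k_\alpha|\geq c|k|^{-\tau-d-2}$ for all $k\neq0$, and define $\zeta$ by $Q(p,\zeta)=\kappa\,\mathbf n\cdot p$ for all $p$. In both cases take $\mu=C\kappa^2$, so that $P\le\kappa^C$.

For $\xi\in[0,1]^d$ let $T=h(\xi+i\zeta)-E$ and $D_k=Q(\xi+i\zeta+k_\alpha)-E$. Resonant points satisfy $c\kappa\le|k_\alpha|\le C\kappa$. In case (b), $\Im D_k=2\kappa\,\mathbf n\cdot(\xi+k_\alpha)$.

Let $C_1$ be the constant of Lemma \ref{chain}. Put $b=\kappa^{c_1}$ and $l=b^{C_1+2}$, with $c_1$ so small that $l\le\kappa^{1/2}$ and, in case (b),
\begin{equation}\label{sep}
|\Im(D_k-D_{k'})|\geq2\kappa^{1/2}\quad\text{for }0<|k-k'|\le2l .
\end{equation}
A sequence of distinct resonant points with steps at most $b$ has at most $b^{C_1}$ terms. This is Lemma \ref{chain} in case (a), and follows from \eqref{sep} in case (b). With $C_2$ large, put
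\[
N=\lceil\kappa^{C_2}\rceil,\qquad\delta=N^{-q-2},\qquad\Lambda=\Z^d\times[-N,N],
\]
and for $k\in\Lambda$ let $W=W(k)=\{k'\in\Lambda:|k'-k|\le l\}$.

\smallskip
\textit{Bounds in the cubes $W$.} We claim that
\begin{equation}\label{wegner}
\mes\{\xi\in[0,1]^d:\ \|T_W^{-1}\|>\delta^{-1}\}\le C|W|\delta .
\end{equation}
This set is empty unless $W$ contains a resonant point for some $\xi$. So we may assume $c\kappa\le|k_\alpha|\le C\kappa$.

In case (a), $T_W$ is self-adjoint, and its derivative in $\xi$ in the direction $k_\alpha/|k_\alpha|$ is at least $c\kappa-Cl\geq1$. Each eigenvalue therefore moves with speed at least $1$, which gives \eqref{wegner}.

In case (b), a point $k'\in W$ can be resonant only when $\xi$ lies in the slab $|\Im D_{k'}|\le v+1$. Let $W'=W\setminus\{k'\}$. In this slab $\|T_{W'}^{-1}\|\le2\kappa^{-1/2}$ by \eqref{sep}, and $\|\partial_{\mathbf n}T_{W'}\|\le C\kappa$. So the Schur complement $\Sigma$ of $T_{W'}$ in $T_W$, which is a scalar, satisfies $\partial_{\mathbf n}\Im\Sigma=2\kappa+O(1)$. Since $\|T_W^{-1}\|\le1+C/|\Sigma|$, we get \eqref{wegner} again.

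Only $C\kappa^dN$ points $k$ matter. Hence outside a set of measure $\kappa^CN\delta\le N^{-q}$, we have $\|T_{W(k)}^{-1}\|\le\delta^{-1}$ for all $k\in\Lambda$. Fix such a $\xi$.

\smallskip
\textit{Inverting $T_\Lambda$.} For $k\in\Lambda$ let $u=T_W^{-1}\delta_k$. Let $\mathcal C$ consist of $k$ and all resonant points of $\Lambda$ that can be reached from $k$ through such points with steps at most $b$. Then
\[
Y=\{k'\in\Lambda:\dist(k',\mathcal C)\le b/2\}\subset W .
\]
If $b/4\le\dist(k',\mathcal C)\le3b/4$, then $k'$ is at distance at least $b/4$ from $k$ and from all resonant points of $\Lambda$. So $|u(k')|\le\kappa^C\delta^{-1}e^{-\rho b/4}$ by \eqref{nonres}. Now
\[
w:=T_\Lambda\one_Yu-\delta_k=\one_{\Lambda\setminus Y}\widehat V\one_Yu-\one_Y\widehat V\one_{W\setminus Y}u .
\]
In each term $\widehat V_{k'-k''}u(k'')$ on the right, either $|k'-k''|\geq b/4$ or the preceding bound applies to $u(k'')$. Therefore
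\[
|w(k')|\le\kappa^C\delta^{-1}e^{-\rho b/8}e^{-2|k'-k|/\kappa}.
\]
Put $\gamma=1/\kappa$. The matrix $\mathcal U$ with columns $\one_Yu$ satisfies $\|\mathcal U\|_\gamma\le\kappa^C\delta^{-1}$ and $\|T_\Lambda\mathcal U-1\|_\gamma\le1/2$. As $T_\Lambda$ has compact resolvent, it is invertible. Its inverse $\Gamma$, extended by zero, satisfies $\|\Gamma\|_\gamma\le N^C$.

\smallskip
\textit{From $T$ to $B$.} Evaluate $A,R,\chi$ at $\xi+i\zeta$ and let $X=1+\Gamma\chi$. Using $1-\chi R=TR$, we find
\[
XA-1=(\Gamma\widehat V-1)\one_{\Lambda^c}R\chi,\qquad AX-1=R\one_{\Lambda^c}(\widehat V\Gamma-1)\chi .
\]
Hence $XX^*B-1=(XA-1)+X(AX-1)^*A$ is a sum of two terms $S\one_{\Lambda^c}S'$ with $\|S\|_\gamma\|S'\|_\gamma\le N^C$. The $(0,n)$ block of such a term is at most $N^Ce^{-\gamma\max(|n|,N)}$. So $\xi$ is $(N,\gamma,C\log N)$-good with $g=\one_0XX^*$. For large $C_2$ and $\kappa$, this is the initial estimate.
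\end{proof}

\begin{lem}\label{finite}
For every $V\in\mathcal A_\rho$ and every real $z=E$, we have $\ell(A)>-\infty$.
\end{lem}

\begin{proof}
Take $\zeta,\mu,B$ from Proposition \ref{large}(b). For a large integer $s$, let $\mathcal E_s$ be the spectral projection of $B(\xi)$ for $[0,e^{-s}]$. By Theorem \ref{ldt}, outside a set of measure $e^{-s^\sigma}$ we have
\[
\|\one_0\mathcal E_s\|=\|gB\mathcal E_s-r\mathcal E_s\|\le e^{-cs}.
\]
For every $\xi$, $\|\one_0\mathcal E_s\|_{\tr}\le2\|\one_0(1-B)\|_{\tr}\le2P$. Hence $\Tr\mathcal E_s\le2P(e^{-cs}+e^{-s^\sigma})$. This is summable in $s$, so $\ell(B)>-\infty$.

The function $w\mapsto\ell(A(\cdot+w\zeta))$ is subharmonic for $|\Im w|<2$ and depends only on $\Im w$. At $w=i$ it equals $\ell(B)/2$, which is finite. So it is convex in $\Im w$ and finite at $w=0$.
\end{proof}

\subsection{Energies with small acceleration}

\begin{prop}\label{small}
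If $\mathfrak a(E)<10^{-3}$, then $B=A^*A$ satisfies the initial estimate.
\end{prop}

\begin{proof}
Let $I=[-N,N]$. We first bound the determinant from below. The function $\varphi(t)=t-1-\log t$ is convex and non-negative. Jensen's inequality in an eigenbasis of $B_I$ gives $\tr\varphi(B_I)\le\tr\one_I\varphi(B)\one_I$. Integrating in $\xi$, we get Szeg\H o's inequality
\begin{equation}\label{szego}
\log f_N^*\geq\int_{[0,1]^d}\log f_N\,d\xi\geq|I|\,\ell(B).
\end{equation}
Here $\ell(B)=2\ell(A)$ is finite by Lemma \ref{finite}.

Next we bound the cofactors from above. Since $B_\eta=(A_{-\eta})^*A_\eta$, the hypothesis gives $\gamma\in(0,\rho)$ with $\ell(B_{\pm\gamma})<\ell(B)+\gamma/500$. Let $T$ be either of $B_{\pm\gamma}$, and let $\phi(t)=\frac12\log\max(t,\delta^2)$. By monotone convergence we can fix $\delta\in(0,1)$ such that
\[
\Tr\phi(T^*T)<\ell(B)+\gamma/500 .
\]
The norm of an adjugate is the product of the singular values with the smallest one omitted. Hence
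\[
\|\det(T_I)\,T_I^{-1}\|\le\delta^{-1}\exp\big(\tr\phi(T_I^*T_I)\big).
\]
We claim that, uniformly in $\xi$,
\begin{equation}\label{ergodic}
|I|^{-1}\tr\phi(T_I^*T_I)\longrightarrow\Tr\phi(T^*T)\qquad(N\to\infty).
\end{equation}
Write $\phi(t)=(t-1)\phi_1(t)$ with $\phi_1$ continuous. Since $\|T_I^*T_I-1\|_{\tr}\le C|I|$ and $\Tr|T^*T-1|<\infty$, it suffices to treat polynomials $\phi_1$. For these, the exponential decay of the blocks gives
\[
\tr\phi(T_I^*T_I)=\sum_{n\in I}\tr\phi(T^*T)(\xi+n\alpha)_{00}+O(1),
\]
and \eqref{ergodic} follows from unique ergodicity.

Now $\det T_I=f_N$ and $(T_I^{-1})_{0n}=e^{\mp\gamma n}(B_I^{-1})_{0n}$. Using both signs and \eqref{szego}, we get for all large $N$ and all real $\xi$
\[
\|f_N(B_I^{-1})_{0n}\|\le f_N^*\,e^{\gamma N/200-\gamma|n|}.
\]
By \eqref{szego}, Lemma \ref{det} applies for all large $M$. So there are arbitrarily large $N$ such that $f_N\geq f_N^*e^{-N^{1-\sigma}}$ outside a set of measure $e^{-N^\sigma}$. By (G1), the initial estimate holds with $L=\gamma N/200+N^{1-\sigma}+\log2P$.
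\end{proof}

\section{Proof of Theorem \ref{region}}

We first translate the LDT into estimates for $G$.

\begin{lem}\label{green}
Suppose that $B$, with $\zeta=0$, satisfies the initial estimate at $(E,V)$. Then there are a disc $U$ centred at $E$, a neighbourhood of $V$ in $\mathcal A_\rho$, and $\gamma\in(0,\rho)$, $M_0$ with the following property. For every potential in this neighbourhood, every $z\in U$ with $y=|\Im z|>0$ and every $M\geq M_0$, all $\xi$ outside a set of measure $e^{-M^\sigma}$ satisfy
\begin{align}
\|G(z;\xi)_{0n}\|&\le y^{-1}e^{-\gamma M}\qquad(|n|\geq M),\label{g1}\\
\|\one_0G(z;\xi)\|&\le e^{5M^{1-\sigma}}+y^{-1}e^{-\gamma M}.\label{g2}
\end{align}
\end{lem}

\begin{proof}
For fixed $\mu$, the family $B$ depends continuously on $(z,V)$ in the norm $\sup_\xi\|\cdot\|_\rho$. By (G2), Theorem \ref{ldt} applies with the same parameters $N,\gamma_1,L+1$ throughout a neighbourhood of $(E,V)$. We may assume $y\le1$ there.

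Let $\xi$ be $(M,\gamma_1/2,4M^{1-\sigma})$-good, and put $g'=gA^*R$. Then $g'(h-z)=\one_0+r$, that is,
\[
\one_0G=g'-rG .
\]
Here $\|g'_n\|\le Ce^{4M^{1-\sigma}-\gamma_1|n|/2}$, $\|r\|\le CMe^{4M^{1-\sigma}-\gamma_1M/2}$ and $\|G\|\le y^{-1}$. This proves the lemma with $\gamma=\gamma_1/4$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{region}]
\textit{Subcriticality implies $\mathfrak a(E)=0$.} Let $U$ and $\eta_0$ be as in the definition, with $U$ a disc, and fix $\mu$. For $z\in U\setminus\R$ and $|\eta|<\eta_0$, Lemma \ref{dual}(i) shows that $A_\eta$ has the inverse $1+(h_\eta-z)^{-1}\chi$ in $\mathcal M$. By Lemma \ref{convex},
\[
\ell(A_\eta(z))+\ell(A_{-\eta}(z))=2\ell(A(z))\qquad(z\in U\setminus\R).
\]
Both sides are subharmonic in $z\in U$. They agree almost everywhere, hence everywhere. Taking $z=E$ gives $\mathfrak a(E)=0$.

\smallskip
\textit{The initial estimate at $(E,V)$ implies that all nearby pairs are subcritical.} Use Lemma \ref{green}, and fix a nearby potential and $z\in U\setminus\R$. The difference $h(\xi+i\zeta)-h(\xi)$ is $O(|\zeta|)$ relative to $h(\xi)$, uniformly in $\xi\in\R^d$. So $G(z;\cdot)$ is holomorphic and bounded on a tube whose width depends on $z$. Apply Lemma \ref{bern}(ii) to $G_{0n}$ with $S=|n|$, using \eqref{g1} with $M=|n|$. For all large $|n|$ we obtain
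\[
\sup_{\xi\in\R^d}\|G(z;\xi)_{0n}\|\le2y^{-1}e^{-\gamma|n|}.
\]
By covariance, $G_\eta$ is bounded uniformly in $\xi$ for $|\eta|\le\gamma/2$. Let $D$ be multiplication by $Q(\xi+k_\alpha)-z$. The identities $G=D^{-1}-D^{-1}\widehat VG=D^{-1}-G\widehat VD^{-1}$ are preserved by $T\mapsto T_\eta$. So $G_\eta$ is the inverse of $h_\eta-z$. By Lemma \ref{dual}(i), $z\notin\sigma(H(\theta+i\eta))$ for all real $\theta$ and $|\eta|\le\gamma/2$. As $\gamma$ does not depend on $z$, every energy in $U\cap\R$ is subcritical.

\smallskip
Together with Proposition \ref{small}, we have proved
\[
\text{subcritical}\ \Rightarrow\ \mathfrak a=0\ \Rightarrow\ \mathfrak a<10^{-3}\ \Rightarrow\ \text{initial estimate}\ \Rightarrow\ \text{subcritical nearby}.
\]
This gives (i) and (ii). Part (iii) follows from Proposition \ref{large}(a).
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[\bf Proof of Theorem \ref{main}]
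Let $E$ be subcritical. By \S5 the initial estimate holds, so Lemma \ref{green} applies. Choose compact intervals $I'\subset I\subset U$ centred at $E$, with $I'$ strictly shorter than $I$. Fix $\theta\in\R$ and a box $\Pi$ with sides at most $1$. Let $\widehat\psi$ be its indicator function, and let $\nu$ be the spectral measure of $\psi$ for $H(\theta)$. Such vectors $\psi$ span a dense subspace, so it suffices to show that $\nu$ is absolutely continuous in the interior of $I'$. Let $\mathcal P_y$ be the Poisson kernel. We will prove that for large $s$
\begin{equation}\label{goal}
\|\mathcal P_{e^{-s}}*\nu-\mathcal P_{e^{-2s}}*\nu\|_{L^1(I')}\le e^{-cs^\sigma}.
\end{equation}
Taking $s=2^j$, this shows that the Poisson integrals converge in $L^1(I')$ along a sequence. They converge weakly to $\nu$, so the theorem follows.

\medskip
{\bf STEP 1: Averaged estimates}

\smallskip
Let $z=t\pm iy$ with $t\in I$ and $y>0$ small. We use \eqref{g1} and \eqref{g2} at $\bar z$, take adjoints, and use $\|G\|\le y^{-1}$ on the exceptional sets. The choices $M=|n|$ and $M=\lceil\log(1/y)\rceil$ give
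\begin{align}
\int_\Pi\|G(z;\xi)_{n0}\|\,d\xi&\le Cy^{-1}e^{-|n|^\sigma},\label{av1}\\
\int_\Pi y\|G(z;\xi)\delta_0\|\,d\xi&\le Ce^{-(\log(1/y))^\sigma}.\label{av2}
\end{align}
For $\xi\in\Pi$, the set $Z=\{k:|k_\alpha|>C\}$ contains neither $0$ nor a resonant point, and $|k|\le C(1+|n|)$ outside $Z$. So \eqref{nonres} for $u=G\delta_0$ and \eqref{av1} yield
\begin{equation}\label{av3}
\int_\Pi|G(z;\xi)(k,0)|\,d\xi\le Cy^{-1}e^{-c|k|^\sigma}\qquad(k\in\Z^{d+1}).
\end{equation}

{\bf STEP 2: Approximation by finite matrices}

\smallskip
Let $\Lambda=\{k:|k|\le s^{2/\sigma}\}$ and $G_\Lambda=(h_\Lambda-z)^{-1}$. Then
\[
G_\Lambda\delta_0-\one_\Lambda G\delta_0=G_\Lambda\one_\Lambda\widehat V\one_{\Lambda^c}G\delta_0 .
\]
By \eqref{av3}, for $y\geq e^{-2s}$,
\begin{equation}\label{approx}
\int_\Pi\|G_\Lambda\delta_0-G\delta_0\|_{\ell^1}\,d\xi\le s^Ce^{4s-cs^2}\le e^{-s}.
\end{equation}
Let $\lambda_1(\xi)\le\dots\le\lambda_{|\Lambda|}(\xi)$ be the eigenvalues of $h_\Lambda(\xi)$. Let $w_{jk}(\xi)$ be the $(k,0)$ entry of the eigenprojection for $\lambda_j(\xi)$, divided by the multiplicity. Define the complex measure
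\[
\nu_s=\sum_{k\in\Lambda}e^{in\theta}\sum_j(\lambda_j)_*\big(\one_{\Pi_k}w_{jk}\,d\xi\big).
\]
Its total variation is at most $s^C$. Its Borel transform is the right side of \eqref{borel} with $G_\Lambda$ in place of $G$. By \eqref{approx},
\begin{equation}\label{close}
|\mathcal P_y*\nu-\mathcal P_y*\nu_s|\le e^{-s}\quad\text{on }I,\qquad y\in\{e^{-s},e^{-2s}\}.
\end{equation}
Put $\delta=e^{-s/4}$. If $t\in I$ and $|\lambda_j-t|\le\delta$, then $|w_{jk}|\le2\delta\|G_\Lambda(t+i\delta)\delta_0\|$. So \eqref{av2} and \eqref{approx} give
\begin{equation}\label{mod}
\int_{\{\xi\in\Pi:\ |\lambda_j-t|\le\delta\}}|w_{jk}|\,d\xi\le e^{-cs^\sigma}\qquad(t\in I).
\end{equation}

{\bf STEP 3: Smoothness of $\nu_s$}

\smallskip
The functions $\lambda_j$, $\Re w_{jk}$ and $\Im w_{jk}$ are semi-algebraic of degree at most $s^C$. To see this, let $p(\xi,\lambda)=\det(\lambda-h_\Lambda(\xi))$. All its roots in $\lambda$ are real. So by Descartes' rule, the statement that $\lambda$ is the $j$-th root and has multiplicity $o$ is a condition on the signs of $p,\partial_\lambda p,\partial^2_\lambda p,\dots$. Under this condition $w_{jk}=\partial_\lambda^{o-1}p_k/\partial_\lambda^op$, where $p_k$ is the polynomial $p\cdot(\lambda-h_\Lambda)^{-1}(k,0)$. The claim follows from (S1).

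Let $\nu_s'$ be the restriction of $\nu_s$ to $I$. Apply Lemma \ref{smooth} on $\Pi_k$ to $\lambda_j$ and to the real and imaginary parts of $\one_I(\lambda_j)w_{jk}$. By \eqref{mod}, after summing over $j$ and $k$,
\[
\|\nu_s'(\cdot+t)-\nu_s'\|\le s^C\big(|t|e^{s/4}+e^{-cs^\sigma}\big)
\]
in total variation. For $y\le e^{-s}$, the mass of $\mathcal P_y$ outside $|t|\le e^{-s/2}$ is at most $e^{-s/2}$. Hence
\[
\|\mathcal P_y*\nu_s'-\nu_s'\|\le e^{-cs^\sigma}\qquad(y\le e^{-s}).
\]
Also $|\mathcal P_y*(\nu_s-\nu_s')|\le s^Cy$ on $I'$. Using these bounds for $y=e^{-s}$ and $y=e^{-2s}$, together with \eqref{close}, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{thomas}]
For the potential $W$, the operator $H(\theta+i\eta)$ is self-adjoint, so every energy is subcritical. Let $v=|W|_\rho+1$. By Theorem \ref{region}(ii) and compactness, all energies in $[-v,E_*(v)]$ are subcritical for all $V$ close to $W$. Higher energies are subcritical by Theorem \ref{region}(iii), and there is no spectrum below $-v$. Now apply Theorem \ref{main}.
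\end{proof}

\appendix
\section{}

\begin{lem}\label{bern}
Let $0<r\le1\le S$. Let $F$ be holomorphic on $|\Im\xi|\le r$ with values in a Banach space. Assume that $\|F\|$ is $\Z^d$-periodic and at most $e^S$, and let $F^*=\max_{\R^d}\|F\|$.
\begin{itemize}
\item[(i)] If $F^*\geq e^{-S}$, then $\|F(\xi)\|\le F^*e^{2S|\Im\xi|/r}$.
\item[(ii)] There is $c=c(d)>0$ such that if $\beta\geq e^{-S}$ and $\mes\{\xi\in\R^d:\|F(\xi)\|>\beta\}<(cr/S)^d$, then $F^*\le2\beta$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is the three lines theorem on the complex line through $\Re\xi$ in the direction $\Im\xi$. For (ii), suppose $F^*>2\beta$. By (i) and Cauchy's estimate, $\|\nabla F\|\le CSF^*/r$ on $\R^d$. So $\|F\|\geq F^*/2>\beta$ on a cube of side $cr/S$, a contradiction.
\end{proof}

\begin{lem}\label{cartan}
Let $f$ be holomorphic on the complex ball of radius $6r$ centred at $\xi_0\in\R^d$, with $f(\xi_0)\neq0$ and $|f|\le e^K|f(\xi_0)|$. Then for $t>0$ the set
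\[
\{\xi\in\R^d:\ |\xi-\xi_0|\le r,\ |f(\xi)|<e^{-tK}|f(\xi_0)|\}
\]
has measure at most $Cr^de^{-t}$.
\end{lem}

\begin{proof}
For $d=1$ this is Cartan's estimate \cite[Ch.~I, Theorem 11]{Lev80}. In general, apply it on each line through $\xi_0$ and integrate in polar coordinates.
\end{proof}

\section{}

The first lemma adapts Bourgain's separation lemma for lattice points near a sphere \cite[Ch.~19]{Bou05} to the dense set $\{k_\alpha\}$.

\begin{lem}\label{chain}
There is $C_1=C_1(d,\tau)$ such that the following holds if $b$ is large, depending on $Q,\alpha,v$, and $\kappa\geq b^{C_1}$. Let $\xi\in\R^d$, and let $k^i\in\Z^{d+1}$ be a sequence of distinct points with $|k^{i+1}-k^i|\le b$ and $|Q(\xi+k^i_\alpha)-\kappa^2|\le v+1$. Then the sequence has at most $b^{C_1}$ terms.
\end{lem}

\begin{proof}
We extend $u\mapsto u_\alpha$ linearly to $\R^{d+1}$. Let $F$ be spanned by at most $d$ independent integer vectors $u^l$ with $|u^l|\le K$, where $K$ is large. There is a non-zero integer vector $(j,j_0)\perp F$ of size at most $CK^d$. For $u=(m,n)\in F$ we have $n(j\cdot\alpha-j_0)=j\cdot u_\alpha$. So \eqref{dc} gives
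\begin{equation}\label{inj}
|u|\le K^C|u_\alpha|\qquad(u\in F).
\end{equation}
The Gram determinant of the $u^l$ is at least $1$. So the coefficients of $u\in F$ in this basis are also at most $K^C|u_\alpha|$. It follows that if $|Q(p,u^l_\alpha)|\le CK^2$ for all $l$, then the $Q$-orthogonal projection of $p$ on $F_\alpha$ has length at most $K^C$.

Let $L_0=1$ and $L_{r+1}=(bL_r)^{C'}$, with $C'$ large. Suppose that the sequence contains all indices $|i|\le L_{d+1}$. Put
\[
F(i,r)=\operatorname{span}\{k^j-k^i:\ |j-i|\le L_r\}.
\]
Start from $(i,r)=(0,d+1)$. As long as there is $i'$ with $|i'-i|\le L_r/2$ and $F(i',r-1)\neq F(i,r)$, move to $(i',r-1)$. Each move lowers the dimension, which stays between $1$ and $d+1$. So we stop at some $(i,r)$ with $r\geq1$, and then
\[
F(i',r-1)=F(i,r)=:F\quad\text{for all }|i'-i|\le L_r/2 .
\]

Let $K=bL_{r-1}$ and $p^{i'}=\xi+k^{i'}_\alpha$. For each such $i'$, the space $F$ has a basis of vectors $u=k^j-k^{i'}$ with $|u|\le K$. They satisfy
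\[
2|Q(p^{i'},u_\alpha)|=|Q(p^j)-Q(p^{i'})-Q(u_\alpha)|\le CK^2 .
\]
If $\dim F\geq d$, we use $d$ of these vectors and get $|p^{i'}|\le K^C$. This contradicts $Q(p^{i'})\geq\kappa^2-v-1$ when $C_1$ is large. If $\dim F<d$, the projections of all the $p^{i'}$ on $F_\alpha$ are at most $K^C$, and $p^{i'}-p^i\in F_\alpha$. By \eqref{inj}, $|k^{i'}-k^i|\le K^C$. So there are at most $K^C$ such indices $i'$, which contradicts $L_r=K^{C'}$ when $C'$ is large. Hence the sequence has at most $2L_{d+1}\le b^{C_1}$ terms.
\end{proof}

\begin{lem}\label{smooth}
Let $\Pi\subset\R^d$ be a box with sides at most $1$. Let $\lambda,w$ be real semi-algebraic functions on $\Pi$ of degree at most $D$, with $\lambda$ continuous and $|w|\le1$. Let $\delta,\epsilon>0$, and assume that $\int_{\{\lambda\in J\}}|w|\,d\xi\le\epsilon$ for every closed interval $J$ of length $\delta$. Then $\nu=\lambda_*(w\,d\xi)$ satisfies
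\[
\|\nu(\cdot+t)-\nu\|\le D^C\big(|t|/\delta+\epsilon^{1/(d+1)}\big)\qquad(t\in\R)
\]
in total variation.
\end{lem}

\begin{proof}
The function $\lambda$ is differentiable almost everywhere. Split the set where it is differentiable as $S_0\cup S_1\cup\dots\cup S_d$. On $S_0$ all $|\partial_i\lambda|\le\delta/d$, and on $S_i$ the index $i$ is the first with $|\partial_i\lambda|>\delta/d$. By (S1), these sets have degree at most $D^C$.

Let $i\geq1$. By (S1) and (S2), a line in the $i$-th coordinate direction meets $S_i$ in at most $D^C$ points and intervals, and on each interval $\lambda$ is $C^1$ and strictly monotone and $w/|\partial_i\lambda|$ is monotone. The push-forward of $w\,d\xi_i$ from such an interval has a monotone density on an interval, bounded by $d/\delta$. Translation by $t$ changes it by at most $4d|t|/\delta$ in $L^1$. Integrating over the lines gives the first term of the bound.

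It remains to bound $\int_{S_0}|w|$. Suppose that $S_0\cap\{|w|>\beta\}$ has measure at least $\beta$. By (S3) it contains a cube of side $\beta D^{-C}$. On this cube $\lambda$ varies by at most $\delta$, so $\beta^{d+1}D^{-C}\le\epsilon$. This is false for $\beta=D^{C'}\epsilon^{1/(d+1)}$ with $C'$ large. For this $\beta$ we therefore have $\int_{S_0}|w|\le2\beta$, which gives the second term.
\end{proof}

\end{document}
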